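# Welschinger invariants determine the quadratic counts of rational curves on rational surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Brugallé, Rau and Wickelgren that the quadratic Gromov–Witten invariants of rational del Pezzo surfaces equal the Welschinger–Witt invariants. We also define these counts for blow-ups of the plane at any number of points, in every characteristic, and show that they are universal integer combinations of trace forms. One step resembles Chen and Zinger's lifting of relations over unorientable morphisms.

## 1. Introduction

### The problem

Let $S$ be a $k$-rational del Pezzo surface and $D$ a curve class on it. Let $A_0$ be an étale $k$-algebra of degree $n_0=-K_S\cdot D-1$. Kass, Levine, Solomon and Wickelgren [KLSW1, KLSW2], following Levine [L], consider
$$N_{S,D}(A_0)=\sum_u \operatorname{Tr}_{k(u)/k}\langle \operatorname{mass}(u)\rangle . \tag{1}$$
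The sum is over the rational curves of class $D$ through a general embedding $\operatorname{Spec}A_0\subset S$. The mass records the fields of definition of the branches at the nodes (§2.3).

They prove that this form is independent of the embedding. Their hypotheses are that $k$ is perfect of characteristic $\ne2,3$, and that $K_S^2\ge4$, or $K_S^2=3$ and $n_0\neq5$. They also treat some cases with $K_S^2=2$ and $n_0\ge6$. The rank of (1) is a Gromov–Witten number, so what remains to be computed is its class in the Witt ring $W(k)$. Over $\mathbb R$ this class is Welschinger's invariant [W].

For an étale algebra $A$ of degree $n$, put $h=\lfloor n/2\rfloor$. Let $\tau_i(A)$ be the trace form of the étale algebra of $i$-element subsets of $\operatorname{Spec}A$. Define integer combinations $\beta_0,\dots,\beta_h$ of the $\tau_i$ by
$$\sum_i\tau_iT^i\equiv(1+T)^{n-2h}\sum_{i=0}^h\beta_iT^i(1+T^2)^{h-i}\pmod{T^{h+1}}.$$

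In characteristic $\ne2$, write $k_\delta=k[x]/(x^2-\delta)$, and let $a_\delta=\langle2,2\delta\rangle$ be its trace form. An algebra $k_{\delta_1}\times\dots\times k_{\delta_h}\times k^{n-2h}$ is called *multiquadratic*. On it, $\beta_i$ is the $i$-th elementary symmetric function of the $a_{\delta_\alpha}$. An invariant of tuples $(A_j)$ is *$\beta$-integral* if it is an integer combination of products $\prod_j\beta_{i_j}(A_j)$.

Now let $S$ be the blow-up of $\mathbb P^2$ along $\coprod_{j\ge1}\operatorname{Spec}A_j$, and let $D=dH-\sum m_jE_j$ with $m_j\geq0$. Brugallé, Rau and Wickelgren [BRW] show that there is a unique $\beta$-integral invariant $VW_D(A_0,A_1,\dots)$ whose values over $\mathbb R$ are the Welschinger invariants. Their Conjecture 1.2 states that
$$N_{S,D}(A_0)=VW_D(A_0,A_1,\dots)\quad\text{in }W(k). \tag{2}$$

### Previous results

The conjecture is proved in [BRW] for $K_S^2\ge6$. That proof uses the tropical computations [JP, JMPR] and the quadratic Abramovich–Bertram formula of Brugallé and Wickelgren [BW]. The class $-K_S$ is computed in [KLSW1]. An unpublished computation for cubic surfaces with $A_0=k^{n_0}$ is announced in [BW].

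The authors of [BRW] also ask whether characteristics 2 and 3 can be included, and whether $VW_D$ counts curves when more points are blown up.

### New results

We treat the interpolated points as blown-up points of multiplicity one. Fix $d\ge1$, degrees $n_j$ and multiplicities $m_j\ge0$ with
$$\sum n_jm_j=N:=3d-1,$$
and put $r=\sum n_j$. A *configuration* is a closed subscheme $P=\coprod\operatorname{Spec}A_j\subset\mathbb A^2_k\subset\mathbb P^2_k$, with $A_j$ étale of degree $n_j$. Let $X_P$ be the blow-up and $D=dH-\sum m_jE_j$.

Write $\ell(C)=-K\cdot C$, so that $\ell(D)=1$. Call $P$ *general* if every rational curve of plane degree $\le d$ on $X_{P,\bar k}$ has $\ell\ge1$. This is a dense open condition in every characteristic (Lemma 1).

**Theorem A.** There are integers $b_{\mathbf i}$, depending only on $d$, $(n_j)$ and $(m_j)$, with the following property. Let $k$ be any field and $P$ a general configuration over $k$.

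1. The moduli space of genus zero stable maps to $X_P$ of class $D$ is a finite scheme. It carries a canonical nondegenerate symmetric bilinear form $Q(P)$, of rank equal to its length, and
$$Q(P)=\sum_{\mathbf i}b_{\mathbf i}\prod_j\beta_{i_j}(A_j)\quad\text{in }W(k). \tag{3}$$
2. Suppose some point has multiplicity one. Then the right side of (3) is $VW_D$. Moreover $Q(P)=\sum_u\operatorname{Tr}_{k(u)/k}\langle\operatorname{mass}(u)\rangle$ whenever all the maps $u$ are immersions.

**Theorem B.** The conjecture (2) holds under the hypotheses of [KLSW1]. In particular it holds in degrees 5, 4 and 3.

Theorem A has no restriction on the number of points or on the characteristic. When there are more than six points and none has multiplicity one, we prove (3) but do not identify its real values with the symplectically defined invariants. That case lies outside the conjecture.

### Method

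Chen [C] and Chen–Zinger [CZ] lift a homology relation, together with a chain bounding it, along a morphism that need not be relatively orientable. They cut the moduli space along the strata across which the orientation fails to extend. The lifted relation is then corrected by the intersections of the chain with those strata.

Our proof uses Witt residues, which resemble these intersections. If the only residue of $q\in W(K(z))$ on the affine line is at $z=0$, then
$$q(\delta)-q(1)=(\langle\delta\rangle-1)\,\partial_0q .$$
For $K=\mathbb R$ this is their formula for the interval $[\delta,1]$, including the factor 2 that comes from the cut.

We relate the counts at different points of the space of configurations over $\mathbb Z$. There are three kinds of relation.

* **Moving the points (§4).** The obstructing strata have image of codimension two, as in Solomon's real argument [S]. There is no correction.
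* **Moving along $\operatorname{Spec}\mathbb Z$ (§§3–4).** No prime obstructs the orientation. This forces the counts for split algebras to be integers. Integrality arguments of this type appear in [BaW, BRW].
* **Colliding two points $x^2=z$ (§5).** Here there is a correction. We cut at $z=0$ and express the correction through counts with fewer non-rational points.

## 2. Preliminaries

### 2.1. Witt rings

We use four standard facts.

**(W1)** A discrete valuation ring with a chosen uniformizer has two residue homomorphisms on the Witt group of its fraction field. On a unimodular form, the first gives the reduction and the second, $\partial$, gives zero [MH, IV.1]. This includes residue characteristic 2, since a unimodular form becomes diagonalizable after adding $\langle1\rangle$. Applying this along a regular system of parameters gives the following. On an integral regular scheme, a Witt identity between unimodular forms that holds at the generic point holds at every point.

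**(W2)** Let $\operatorname{char}K=0$. A class in $W(K(z_1,\dots,z_n))$ with $\partial=0$ along every hypersurface of $\mathbb A^n_K$ comes from a unique class in $W(K)$. This is Milnor's exact sequence, applied one variable at a time.

**(W3)** A class in $W(\mathbb Q)$ with $\partial_p=0$ for every prime $p$ is an integer [MH, IV.2].

**(W4)** A Witt-valued invariant of étale algebras, compatible with field extensions, vanishes if it vanishes on multiquadratic algebras (Serre, [GMS, Theorem 29.1]). We use this in characteristic zero. It extends to tuples of algebras, one factor at a time.

### 2.2. Forms from sections

Let $U\to T$ be smooth of relative dimension $n$, and let $V$ be a vector bundle of rank $n$ on $U$. An *orientation* is an isomorphism $\omega_{U/T}\otimes\det V\cong\mathcal L^2$. If $U$ is regular, a rational section of $\omega_{U/T}\otimes\det V$ with even divisor defines an orientation.

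Suppose the zero scheme $M$ of a section $\sigma$ is finite over $T$. Then $M$ is a flat local complete intersection over $T$, with dualizing sheaf $\mathcal L^2|_M$. Duality gives a unimodular symmetric form on the direct image of $\mathcal L|_M$, and this form commutes with base change. It is the Scheja–Storch form [BaW, §2].

Over a field, a simple zero $u$ contributes $\operatorname{Tr}_{k(u)/k}\langle\det(d\sigma)/\lambda^2\rangle$, where $\lambda$ generates $\mathcal L$ at $u$. We call $\det(d\sigma)/\lambda^2$ the *weight* of $u$.

### 2.3. Mass

Let $u:C\to X$ be a family of immersions of smooth rational curves into smooth surfaces. The complement $\mathcal D$ of the diagonal in $C\times_XC$ is finite and flat over the base. It has a free involution $\iota$.

The *mass* of $u$ is the norm, from $\mathcal D/\iota$ to the base, of the discriminant of the étale double cover $\mathcal D\to\mathcal D/\iota$. Locally on the base it is a unit, defined up to squares of units. Over a field,
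$$\operatorname{mass}(u)=\prod_{\{a,b\}}(t(a)-t(b))^{2I(a,b)}. \tag{4}$$
Here $\{a,b\}$ runs over pairs of distinct points with the same image, $I(a,b)$ is the intersection number of the two branches, and $t$ is a function separating the points involved. For nodal curves this is the mass in (1); see [KLSW1, §1.2.4].

### 2.4. Curves with $\ell\le0$

Rational curves of plane degree $\le d$ lie in finitely many classes. By properness of the space of stable maps [AO], the configurations carrying such a curve with $\ell\le0$ form a closed set. So do those carrying one with $\ell<0$.

**Lemma 1.**

(a) Let $S$ be a del Pezzo surface with a smooth anticanonical curve, over an algebraically closed field. On the blow-up of $S$ at any number of generic points, every rational curve has $\ell\ge1$.

(b) In characteristic zero, the configurations carrying a rational curve of degree $\le d$ with $\ell<0$ have codimension at least two.

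(c) In characteristic zero, let $X_0$ be the blow-up of $\mathbb P^2$ at the origin $o$, at the infinitely near point in the direction $y=0$, and at generic further points. Let $\Theta$ be the $(-2)$-curve over $o$. Every rational curve on $X_0$ other than $\Theta$ has $\ell\ge1$.

*Proof.* We specialize the points onto a genus one curve, a classical device (see [dF]). Suppose a surface has a smooth anticanonical curve $\Gamma$ of genus one. Then a sum of rational curves has $\ell\ge0$. If $\ell=0$, it is disjoint from $\Gamma$, so its class is trivial on $\Gamma$. Recall also that rational curves specialize to sums of rational curves.

(a) Over a large field, choose the points on $\Gamma\subset S$, independent in $\operatorname{Pic}\Gamma$ modulo $\operatorname{Pic}S$. An effective class that is trivial on $\Gamma$ then comes from $S$. This is impossible, because $-K_S$ is ample.

(b) Suppose the locus contains a hypersurface. Let $Y\subset(\mathbb P^2)^r$ be its closure, of multidegree $(e_1,\dots,e_r)\neq0$, and let $\Gamma$ be a smooth cubic. Then $Y\cap\Gamma^r$ lies in the diagonals, so it is a divisor $\sum c_{ij}\{p_i=p_j\}$. Restricting to the $i$-th factor gives $\sum_{j\ne i}c_{ij}p_j\sim e_iH|_\Gamma$ for all choices of distinct $p_j$. Hence all $c_{ij}$ vanish, and so do all $e_i$. This is a contradiction.

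(c) Take a cubic $\Gamma$ tangent to $y=0$ at $o$. Put the other points $p_i$ on it, with $H,o,p_i$ independent in $\operatorname{Pic}\Gamma$. A class trivial on $\Gamma$ then has plane degree zero. The curves of plane degree zero are $\Theta$ and $(-1)$-curves. ∎

## 3. The count over $\mathbb Z$

Let $B$ be the smooth $\mathbb Z$-scheme of configurations, and $B^\circ$ the open set of general ones. Let $R$ be the moduli scheme of degree $d$ maps $f:C\to\mathbb P^2$, with $C$ smooth of genus zero and $f$ birational onto its image. It is smooth and quasi-projective over $\mathbb Z$, with irreducible fibres of dimension $N$.

Let $U\to B$ parametrize a map $f\in R$ together with pairwise disjoint effective divisors $Z_p\subset f^{-1}(\mathbb A^2)$. These are indexed by the points $p$ of $P$, and $\deg Z_p$ is the multiplicity of $p$. The description is étale local on $B$, and it descends. The scheme $U$ is smooth of relative dimension $2N$.

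Put $Z=\sum Z_p$, and use $\mathcal O_Z$ also for its direct image on $U$. Define
$$V=\bigoplus_p\mathcal O_{Z_p}^{\oplus2},\qquad \sigma=\big((x-x(p),\,y-y(p))|_{Z_p}\big)_p ,$$
where $x,y$ are pulled back by $f$. Let $M$ be the zero scheme of $\sigma$ over $B^\circ$.

**Lemma 2.** $M$ is the moduli space of genus zero stable maps to $X_P$ of class $D$. It is finite over $B^\circ$.

*Proof.* At a zero we have $Z_p\subset f^{-1}(p)$, so the strict transform of $f$ has $\ell\le1$. Generality forces $Z_p=f^{-1}(p)$. By Nakayama's lemma this equality also holds in families, so $f$ lifts to $X_P$.

Conversely, $\ell(D)=1$ forces a stable map of class $D$ to have irreducible domain and to be birational onto its image. It gives a zero with $Z=u^{-1}(E)$. Hence $M$ is the space of stable maps, and is proper over $B^\circ$.

A complete curve in a fibre would give a geometrically ruled surface mapping onto $X_P$. Then $X_P$ would have Picard number at most two. So $P$ would be one point of multiplicity $3d-1>d$, and in that case the fibre is empty. ∎

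Where $Z$ is étale, order its points locally. The Jacobian of the evaluation map to $(\mathbb A^2)^N$ is then a section $J$ of $\omega_{U/B}\otimes\det V$, independent of the ordering.

Let $\Delta$ be the mass of the generic plane curve $f$. Choose a rational function $t$ on the universal curve over $R$, nonconstant on the generic fibre. Take discriminants and resultants of divisors with respect to $t$, and put
$$\mu=\Delta\prod_p\operatorname{disc}(Z_p).$$
The square class of $\mu$ does not depend on $t$.

**Lemma 3.** The divisor of $\mu J$ on $U$ is even.

*Proof.* The assertion is étale local. Suppose first that $f$ is an immersion, and take $t$ to be an affine coordinate on $C$. The normal bundle of $f$ is $\mathcal O(N-1)$. The Jacobian is the determinant of evaluation of its sections at the $N$ points. It is therefore a unit times their Vandermonde determinant.

Let $v_p$ be the Vandermonde determinant of the points of $Z_p$. Passing from these points to their symmetric functions divides the Jacobian by $v_p$. Passing from values at these points to the basis $1,t,t^2,\dots$ of the two copies of $\mathcal O_{Z_p}$ divides it by $v_p^2$. Hence
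$$J=\text{unit}\cdot\prod_{\{p,p'\}}\operatorname{Res}(Z_p,Z_{p'})\cdot\prod_p\operatorname{disc}(Z_p)^{-1}. \tag{5}$$
This formula holds over $\mathbb Z$, and it remains valid if the $Z_p$ are allowed to meet. On $U$ the resultants are units. By §2.3, $\Delta$ is a unit times a square. So $\mu J$ is a unit times a square near every immersion.

Immersions are dense in $R$ in every characteristic, because the vanishing of $df$ at a given point has codimension two. The only divisors left to check are therefore preimages of divisors of non-immersions in $R_{\mathbb Q}$.

We use [KLSW2, Theorems 1.3 and 1.4] for $\mathbb P^2$ in characteristic zero. Outside the preimage of a codimension two subset of $(\mathbb P^2)^N$, the Jacobian of evaluation has divisor $D_{\rm cusp}$, and the discriminant of the double point scheme has divisor $D_{\rm cusp}+2D_{\rm tac}$. The latter discriminant is $\Delta$ up to squares.

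A divisor of $R_{\mathbb Q}$ is an $(N-1)$-dimensional family of distinct irreducible curves, so its members pass through $N-1$ general points. Its preimage in the space of $N$-pointed maps thus dominates a hypersurface of $(\mathbb P^2)^N$. The cited result applies at its generic point and gives even order. ∎

Orient $V$ by $\mu J$. By §2.2 we obtain **a unimodular form $Q$ on $B^\circ$, over $\mathbb Z$.** Its fibre at $P$ is the form $Q(P)$ of Theorem A.

**Lemma 4.** Suppose some point has multiplicity one. Over the generic configuration in characteristic zero, all the plane curves $f$ are immersed. Over any general configuration, an immersion $u:C\to X_P$ of class $D$ is a simple zero of weight $\operatorname{mass}(u)$.

*Proof.* Take the geometric generic configuration, and blow up all points except one of multiplicity one. On this surface our curve passes through a generic point, so it is free [K, II.3.11]. It has $\ell=2$, so the tangent bundle pulls back to $\mathcal O(2)\oplus\mathcal O$. The curve is therefore immersed. It is the generic member of a one-parameter family whose evaluation map is étale along it. By generic smoothness it is transverse to the exceptional curves. Hence $f$ is an immersion.

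For such an $f$, the divisor $Z$ is étale and $\det d\sigma=J$. The weight is thus $\mu$, up to squares. Blowing up lowers by one the intersection number of each pair of branches through a point of $P$. By (4), $\mu\equiv\operatorname{mass}(u)$.

In general, an immersion $u$ has normal bundle $\mathcal O(-1)$. So the locus of immersions in $M$ is étale over $B^\circ$, and hence regular. On this locus the weight and the mass are local units. Their ratio is a square at the generic points, so it is locally the square of a unit. ∎

## 4. Relations without correction

**Proposition 5.** Let $K$ have characteristic zero, and let $A=(A_j)$ be a tuple of étale $K$-algebras. There is a class $Q(A)\in W(K)$, compatible with field extensions, such that $Q(P)=Q(A)$ for every general configuration of type $A$.

*Proof.* If $d\le2$, then $Q(P)$ is $\langle1\rangle$ when all multiplicities are at most one, and zero otherwise. So assume $d\ge3$.

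The embeddings $\operatorname{Spec}\prod A_j\to\mathbb A^2_K$ form an open subset of $\mathbb A_K^{2r}$ whose complement has codimension at least two. Let $O$ be its local ring at a point of codimension one, with fraction field $F$. By (W2) and (W1), it suffices to show that $Q_F$ contains a unimodular $O$-lattice. Let $\pi:X\to\mathbb P^2_O$ be the blow-up and $E$ its exceptional divisor.

*Step 1: a proper model.* The projections from the points of $P$ embed $X$ in $Y=\mathbb P^2\times\operatorname{Res}_{P/O}\mathbb P^1$. Geometrically it is a complete intersection, with one equation of bidegree $(1,1)$ for each point.

The stack $\mathcal N$ of genus zero stable maps to $Y$, in the class given by $D$, is a smooth proper Deligne–Mumford stack over $O$. The equations of $X$ induce a section of a vector bundle on $\mathcal N$, whose rank is the relative dimension of $\mathcal N$. Let $\mathbf M$ be its derived zero locus, with the Koszul complex as structure sheaf.

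This is the derived stack of stable maps to $X$ of class $D$. Its generic fibre has the expected dimension, so it is the ordinary scheme $M_F$.

*Step 2: orienting $\mathbf M$.* For a sheaf $\mathcal F$ on $X$, let $\lambda(\mathcal F)$ be the determinant of cohomology of $Lu^*\mathcal F$ along the universal curve. Let $\mathfrak M$ be the stack of nodal genus zero curves. The determinant of the tangent complex of $\mathbf M$ over $O$ is $\lambda(T_X)\otimes\det\mathbb T_{\mathfrak M}$.

The second factor is a square. Indeed, it is trivial on the open substack $B\mathrm{PGL}_2$, so it is a multiple of the irreducible boundary divisor. At a curve with one node, let $T_1,T_2$ be the tangent lines of the two branches. The deformation space is $T_1\otimes T_2$. The infinitesimal automorphisms have determinant $(T_1\otimes T_2)^{-1}$, as a character of the torus scaling the two components. So the multiple is 2.

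For the first factor, the coordinates $x,y$ give exact sequences
$$0\to T_X\to\pi^*T_{\mathbb P^2}\oplus\mathcal O_E(E)\to\mathcal O_E^{\oplus2}\to0, \tag{6}$$
$$0\to\pi^*K_{\mathbb P^2}\to K_X\to\mathcal O_E(E)\to0. \tag{7}$$
The Euler sequence and two twists of the Koszul sequence on $\mathbb P^2$ give
$$[T_{\mathbb P^2}]-[K_{\mathbb P^2}]=7[\mathcal O]-6[\mathcal O(-1)].$$
Since $\lambda(\mathcal O)$ is trivial, these sequences give an isomorphism
$$\lambda(T_X)\cong\lambda(K_X)\otimes\big(\lambda(\mathcal O(-H))^{3}\otimes\lambda(\mathcal O_E)\big)^{-2}.$$

So the only possible obstruction lies where $u^*K_X$ has cohomology. By Lemma 1(b), every component of every map in $\mathbf M$ has $\ell\ge0$. Thus $u^*K_X$ has degree $-1$ on one component and degree $0$ on all the others. Such a bundle has no cohomology, so $\lambda(K_X)$ is canonically trivial. We obtain a line bundle $\mathcal L$ on $\mathbf M$ whose square is the determinant of the cotangent complex.

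*Step 3: the lattice.* Serre duality holds for $\mathcal N/O$; see [N] and [HP, §3]. It can also be deduced from duality on the projective coarse space, which is étale locally the quotient of a smooth scheme by a finite group of invertible order.

Combined with the self-duality of the Koszul complex, it makes $R\Gamma(\mathbf M,\mathcal L)$ a self-dual perfect complex of $O$-modules. By universal coefficients, the induced pairing on $H^0/\text{torsion}$ is perfect. Over $F$ this pairing is, up to an overall sign, the form of §2.2 for $M_F$ with the orientation of Step 2; compare [BaW, §2.2].

*Step 4: comparing the orientations.* Let $\bar U$ be the $\mathbb Q$-variety of pairs $(f,Z)$, with $Z\subset f^{-1}(\mathbb A^2)$ of degree $N$. Its tangent space relative to $\mathfrak M$ is $H^0(f^*T_{\mathbb P^2})\oplus H^0(\mathcal O_Z(Z))$. The bundle $f^*K_{\mathbb P^2}(Z)$ has degree $-1$, hence no cohomology. So the recipe of Step 2 orients the bundle $\mathcal O_Z^{\oplus2}$ on all of $\bar U$.

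This orientation induces that of Step 2 on $M_F$. To see this, note that a lift of $f$ to $X$ is a divisor $Z$ with a factorization of $f|_Z$ through $P$, subject to an open condition. This description is valid over derived bases [KR, §4.1]. It identifies the tangent triangle of the zero scheme of $\sigma$ with the cohomology of (6). Also, (7) pulls back to the sequence for $f^*K_{\mathbb P^2}(Z)$.

Lemma 3, applied to a single divisor of degree $N$, gives a second orientation $\Delta\operatorname{disc}(Z)J$ on $\bar U$. The two differ by a rational function $\varphi$ with even divisor. We claim that $\varphi$ is a constant times a square.

Pull $\varphi$ back to the affine space of binary forms $(f_0,f_1,f_2,\zeta)$. Here $Z=\{\zeta=0\}$, and $f_0=0$ is the preimage of the line at infinity. Triples with a base point have codimension two. Maps that are $e$-fold covers have codimension $(e-1)(3d/e-2)$, which is at least two because $d\geq3$. So unique factorization gives
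$$\varphi=c\,\operatorname{Res}(f_0,\zeta)^n\psi^2,\qquad c\in\mathbb Q^*.$$
The function $\varphi$ has bidegree $(0,0)$ in $(f,\zeta)$, and the resultant has bidegree $(3d-1,d)$. One of $3d-1$ and $d$ is odd, so $n$ is even. The square root of $\varphi/c$ is invariant under the connected group of reparametrizations and scalings. It therefore descends to $\bar U$, which proves the claim.

Finally, on $U$ we have
$$\operatorname{disc}(Z)=\prod_p\operatorname{disc}(Z_p)\cdot\Big(\prod_{p<p'}\operatorname{Res}(Z_p,Z_{p'})\Big)^2 .$$
Transposing two points of $\operatorname{Spec}A_j$ multiplies the product of resultants by $(-1)^{m_j}$. So its square has the square class of $\prod_j\operatorname{disc}(A_j)^{m_j}$.

The orientation defining $Q$ and that of Step 2 therefore differ by a constant in $K^*\subset O^*$. Step 3 now provides the required lattice. ∎

**Proposition 6.** If all the $A_j$ are split, then $Q(A)$ is an integer.

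*Proof.* We may take $K=\mathbb Q$. By Lemma 1(a), the generic ordered configuration in characteristic $p$ is general. So $Q$ is unimodular over the local ring of $\mathbb A^{2r}_{\mathbb Z}$ at the prime $(p)$. Hence $\partial_pQ(A)$ vanishes over a purely transcendental extension of $\mathbb F_p$, and therefore over $\mathbb F_p$. This holds for every $p$, so (W3) applies. ∎

## 5. The relation with a correction

We work in characteristic zero. The following identity is of the kind introduced in [BW]; we include a proof.

Let $\Lambda$ be an étale algebra of degree $2e$. Complementation is an involution on the $e$-element subsets of $\operatorname{Spec}\Lambda$. Twist the algebra of these subsets by $\sqrt\delta$ using this involution, and let $\tau_e^\delta(\Lambda)$ be the resulting trace form.

**Lemma 7.** 
$$\langle\delta^e\rangle\,\tau_e^\delta(\Lambda)=\tau_e(\Lambda)+(a_\delta-2)\sum_{i=1}^e(-1)^{i-1}\tau_{e-i}(\Lambda).$$

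*Proof.* By (W4) we may assume that $\Lambda$ is a product of $e$ quadratic algebras, with trace forms $\theta_\alpha=\langle2,2\epsilon_\alpha\rangle$. Then $\sum\tau_iT^i=\prod(1+\theta_\alpha T+T^2)$. Put $c=a_\delta-2=\langle2\delta\rangle-\langle2\rangle$. Since $\langle\delta\rangle a_\delta=a_\delta$, we have $c(c+2)=0$.

Sort the subsets by the number of points they take from each pair. Those taking one point from every pair contribute
$$\langle\delta^e\rangle\prod\langle2,2\delta\epsilon_\alpha\rangle=\prod(\theta_\alpha+c)$$
to the left side. Complementation permutes the other types freely. So the left side is
$$\prod(\theta_\alpha+c)+(c+2)\cdot\tfrac12\Big(\tau_e-\prod\theta_\alpha\Big),$$
where the half is an integer polynomial in the $\theta_\alpha$.

It suffices to prove the identity in $\mathbb Z[\theta_\alpha][c]/(c(c+2))$, that is, at $c=0$ and at $c=-2$. At $c=0$ both sides equal $\tau_e$. At $c=-2$ both equal $\prod(\theta_\alpha-2)$; for the right side, set $T=-1$ and use $\tau_{e-i}=\tau_{e+i}$. ∎

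Fix a tuple $A'$ of étale $K$-algebras with multiplicities, of total multiplicity $N-2m$. Let $Q_\delta$ be the invariant obtained by adjoining $K_\delta$ with multiplicity $m$. For $0\le i\le m$, let $Q^{(i)}$ be the invariant obtained by adjoining two rational points of multiplicities $m+i$ and $m-i$.

**Proposition 8.** 
$$Q_\delta=Q^{(0)}+(a_\delta-2)\sum_{i=1}^m(-1)^{i-1}Q^{(i)}. \tag{8}$$

For degenerations of del Pezzo surfaces, this is the formula of [BW], which extends Brugallé's real formula [B]. We need it for arbitrarily many points. There the limit curves are not known to be immersed or transverse to the wall, so we will perturb the equations.

*Proof.* Let $P'$ be the generic configuration of type $A'$, and let $F$ be its field of definition. Consider the pair of points $x^2=z$, $y=0$. We cut at $z=0$ by substituting $z=\delta s^2$. Over $\mathbb R$ this selects one side of the wall. The two points become $p_\pm=(\pm s\sqrt\delta,0)$.

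There are $m+2$ cases to treat: the twisted case $Q_\delta$, and the cases $Q^{(i)}$, in which $\sqrt\delta$ is replaced by $1$. In the twisted case, all constructions are made over $F_\delta$ and descended by exchanging $+$ and $-$.

*Step 1: extending to the wall.* Define $U'$ like $U$, but allow the divisors $Z_+$ and $Z_-$ belonging to $p_\pm$ to meet. Put $\Sigma=Z_++Z_-$, and let $Z'$ be the sum of the other divisors. Set
$$V'=\mathcal O_{Z_+}\oplus\mathcal O_{Z_-}\oplus\mathcal O_\Sigma\oplus\mathcal O_{Z'}^{\oplus2},\qquad \sigma'=(x-s\sqrt\delta,\ x+s\sqrt\delta,\ y,\ \sigma|_{Z'}).$$

The natural map $V'\to V$ has determinant $\operatorname{Res}(Z_+,Z_-)$. Write $J'$ for $J$ viewed as a rational section of $\omega\otimes\det V'$. It is given by (5) with the factor $\operatorname{Res}(Z_+,Z_-)$ removed. Thus $\mu J'$ has even divisor and orients $V'$.

Over $F((s))$ the configuration is general, because an affine transformation moves any pair of points to $p_\pm$. There, $Z_+$ and $Z_-$ are disjoint at every zero, and we recover the form of §3.

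*Step 2: the zero scheme is finite over $F[[s]]$.* Take a zero with $s=0$. The pull-back of the ideal $(x^2,y)$ vanishes on $\Sigma$. On the surface $X_0$ of Lemma 1(c), this ideal defines the part of the relative canonical divisor lying over $o$. So the strict transform of $f$ has $\ell\le1$. In characteristic zero such a curve does not move. Hence the special fibre is finite.

Next take a point of the generic fibre. After a finite base extension, blow up $P'$, then $p_+$, then the strict transform of $p_-$. This gives a smooth family of surfaces with special fibre $X_0$.

By Lemma 1(c), the stable limit of our curve has one component mapping birationally onto a curve with $\ell=1$. All its other components are constant or map onto $\Theta$, so they are contracted in $\mathbb P^2$. Thus the limit plane curve lies in $R$. The divisors also have limits, and these satisfy the equations.

So every point of the generic fibre specializes. The zero scheme is separated and quasi-finite over a complete discrete valuation ring, and it is therefore finite.

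By (W1), each term of (8), viewed in $W(F)$, is now the class of the form at $s=0$ in the corresponding case. Since $W(K)\to W(F)$ is injective, it suffices to prove (8) for these forms.

*Step 3: a common perturbation.* Set $s=0$. Let $U^\flat$ parametrize $f$, $\Sigma$ and the divisors indexed by $P'$. Each $U'$ is finite over $U^\flat$. Each $\sigma'$ is the image of the same section $(x,y,\sigma|_{Z'})$ of
$$V^\flat=\mathcal O_\Sigma\oplus\mathcal O_\Sigma\oplus\mathcal O_{Z'}^{\oplus2}.$$

Restrict to an open set of $U^\flat$ that contains the images of all the zeros and on which $V^\flat$ is trivial. Add a vector $\varepsilon=(\varepsilon_1,\dots,\varepsilon_{2N})$ of indeterminates to this section. Let $\sigma'_\varepsilon$ be the induced sections of the bundles $V'$.

Over $F[[\varepsilon]]$, each zero scheme is the disjoint union of a finite part and a part with empty special fibre. Since $U'\to U^\flat$ is finite, whether a zero belongs to the finite part depends only on its image in $U^\flat$. By (W1), it suffices to prove (8) for the generic fibres of the finite parts.

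To describe these, let $\varepsilon$ vary in $\mathbb A^{2N}$. The total zero scheme then consists of a point of $U'$ together with an element
$$\xi\in\ker(\mathcal O_\Sigma\to\mathcal O_{Z_+}\oplus\mathcal O_{Z_-}),$$
namely the perturbed value of $x$. Write $Z_\pm=g+h_\pm$, with $h_+$ and $h_-$ disjoint. The locus where $\deg g=n$ has codimension $n$ in $U'$, and on it the kernel has dimension $n$. So every stratum of the total zero scheme has dimension $2N$. Only generic points of strata can lie over the generic $\varepsilon$.

At such a point:

* $f$ is generic;
* $g$, $h=h_++h_-$ and $Z'$ consist of distinct generic points;
* $\xi$ vanishes to order exactly one at each point of $g$.

The equations $\xi|_{Z_\pm}=0$ have independent differentials there. By generic smoothness, all zeros of $\sigma'_\varepsilon$ over the generic $\varepsilon$ are simple.

Group these zeros by their image $\eta$ in $U^\flat$. Let $\kappa$ be the residue field of $\eta$, and write $\Sigma=2g+h$ with $\deg h=2e$. By the third property, each point of $g$ must occur once in $Z_+$ and once in $Z_-$. So the zeros over $\eta$ correspond exactly to the splittings $h=h_++h_-$ with the required degrees.

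For $Q^{(i)}$, these form the scheme of $(e-i)$-element subsets of $h$, which is empty if $i>e$. For $Q_\delta$, they form the twisted scheme of $e$-element subsets.

*Step 4: the weights.* At these zeros $J'$ and $\mu$ are units. So the weight is $\rho\mu$ up to squares, where $\rho=\det(d\sigma'_\varepsilon)/J'$.

Over $\bar\kappa$, the formal neighbourhood of any zero over $\eta$ parametrizes deformations of $f$, of $Z'$, of the points of $h$, and of two points near each point of $g$. In this description, $V'$, $\sigma'_\varepsilon$ and $J'$ do not depend on how $h$ is split. Thus $\rho$ takes the same value at all geometric zeros over $\eta$, in all $m+2$ cases. In particular $\rho\in\kappa^*$.

The only factor of $\mu$ that depends on the splitting is
$$\operatorname{disc}(Z_+)\operatorname{disc}(Z_-)=\frac{\operatorname{disc}(g)^2\operatorname{Res}(g,h)^2\operatorname{disc}(h)}{\operatorname{Res}(h_+,h_-)^2}.$$
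In the untwisted cases, the denominator is a square in the residue field of the zero. In the twisted case, exchanging $h_+$ and $h_-$ multiplies their resultant by $(-1)^e$. So there the denominator has the square class of $\delta^e$.

Hence there is one $w\in\kappa^*$ such that the zeros over $\eta$ contribute the transfer of $\langle w\rangle\tau_{e-i}(\mathcal O_h)$ to $Q^{(i)}$, and the transfer of $\langle w\delta^e\rangle\tau_e^\delta(\mathcal O_h)$ to $Q_\delta$. Apply Lemma 7 and sum over $\eta$. ∎

## 6. Proofs of the theorems

*Proof of Theorem A.* Work first in characteristic zero, with all the $A_j$ multiquadratic. Apply (8) to each quadratic factor $K_{\delta_\alpha}$ in turn. This gives
$$Q(A)=\sum_{(i_\alpha)}q_{(i_\alpha)}\prod_{\alpha:\ i_\alpha>0}(-1)^{i_\alpha-1}(a_{\delta_\alpha}-2). \tag{9}$$
Here $q_{(i_\alpha)}$ is the split count in which the $\alpha$-th pair of multiplicities $(m,m)$ is replaced by $(m+i_\alpha,m-i_\alpha)$, with $0\le i_\alpha\le m$. It is an integer by Proposition 6.

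So (9) is an integer polynomial in the $a_{\delta_\alpha}$. It has degree at most one in each variable, and it is symmetric in the variables belonging to each $A_j$. It is therefore of the form (3). By Proposition 5 and (W4), formula (3) holds for all étale algebras in characteristic zero.

Both sides of (3) are represented by unimodular forms on the integral regular scheme $B^\circ$. They agree at its generic point. By (W1) they agree at every point, in every characteristic. Together with Lemma 2, this proves part 1.

Now suppose some point has multiplicity one. The formula in terms of masses is Lemma 4. For each tuple of real étale algebras, that lemma also lets us choose a general real configuration for which all the curves are immersed. Regard any of the multiplicity-one factors as point constraints. By generality, these curves are all the stable maps through the constraints, and they are regular.

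After a small generic real perturbation of the almost complex structure, each curve deforms uniquely to a nodal one. By Gromov compactness no other curves appear. Two conjugate branches with intersection number $I$ produce a number of solitary nodes congruent to $I$ modulo 2. Other pairs of branches produce none. By (4), the sign of the mass is therefore Welschinger's sign.

Thus the right side of (3) is $\beta$-integral, and its real values are the Welschinger invariants. By the uniqueness in the definition of $VW_D$, it equals $VW_D$. ∎

*Proof of Theorem B.* If $k$ is finite, pass to an infinite union of extensions of odd degree. This is injective on Witt rings, and the invariants commute with it [KLSW1, §1.2.4]. So we may assume that $k$ is infinite, and choose a line at infinity missing the blown-up points.

Suppose $n_0\ge1$. The surface $S$ has a smooth anticanonical curve. For $K_S^2\ge3$ this is Bertini's theorem. For $K_S^2=2$, take the preimage of a line transverse to the branch quartic.

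By Lemma 1(a), adding a general embedding of $\operatorname{Spec}A_0$ with multiplicity one gives a general configuration $P$. The curves counted by $Q(P)$ are the nodal curves in (1), and they have the same nodes. Part 2 of Theorem A gives
$$N_{S,D}(A_0)=Q(P)=VW_D(A_0,A_1,\dots).$$

If $n_0=0$, then $K_S^2\ge3$, and the curves with $\ell=1$ are the lines of the anticanonical embedding. Both sides of (2) equal $1$ if $D$ is the class of a line, and $0$ otherwise. ∎
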